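\documentclass[11pt]{amsart}
\usepackage{amssymb}
\renewcommand\theenumi{\alph{enumi}}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\ttt}{\mathfrak{t}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\eps}{\epsilon}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Localization with observables]{Localization for the
two-dimensional Yang-Mills integral with observables}
\author{Claude}
\date{Autonomous unpublished manuscript}
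\maketitle

\section{Introduction}

Sections 2 through 6 of this paper show that stationary phase is exact
for the two-dimensional Yang-Mills integral with observables.  The main
Theorem \ref{main} applies to any compact connected structure group,
any closed oriented surface, and any product of Wilson loops, whatever
their crossings and homotopy classes.  It writes the integral as a
convergent sum over the critical sets of the Yang-Mills functional.
The term belonging to a critical set is the Borel sum of a stationary
phase series, which sees only an arbitrarily small neighborhood of that
set.  The critical sets may be singular.  The series at the flat
connections converges, and its sum differs from the integral by an
exponentially small amount (Corollary \ref{flat}).

For the partition function such a decomposition was proposed by Witten
\cite{wi:tw}.  Woodward \cite{wo} defined the partition function by the
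localization formula for the norm-square of the moment map (see also
Paradan \cite{pa}) and proved that the result agrees with the
measure-theoretic definition of L\'evy \cite{le:ym}.  He expected that
observables would be out of reach, because they are not given by
equivariant cohomology classes.  Theorem \ref{main} shows that a
stationary phase definition agrees with L\'evy's for observables too.
The earlier results known to me concern special cases in which the sum
over representations is explicit.  Instanton expansions for simple
loops were found by Gross-Matytsin \cite{gm} on the sphere and by
Griguolo \cite{gr} on the torus, and Nguyen \cite{ng} compared simple
loops on the sphere with perturbation theory.  The $SU(2)$ partition
function in higher genus is resummed in \cite{fg}, \cite{gp}.  For
general observables the leading term at the flat connections is the
semiclassical limit of Forman \cite{fo} and Sengupta \cite{se}; see
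Dang-Nohra \cite{dn} for a recent strengthening.

The proof uses representation theory in place of equivariant
cohomology.  Section 3 shows that the coefficients in the character
expansion are piecewise rational functions of the highest weight, with
poles on translates of the root hyperplanes.  Deep inside one chamber
this is familiar from the fusion operators of Etingof-Varchenko
\cite{ev}, and there are explicit formulas for $SU(2)$ \cite{fk} and
$U(N)$ \cite{le:co}.  The point here is to treat the weights near the
walls as well, and to show that the same rational functions appear in
every chamber.  The sum then extends over a full lattice, as it does in
\cite{wo} for the partition function, and its Fourier transform is a
spline.  Section 4 decomposes this spline into cones pointing away from
the origin.  It is modelled on Paradan's formula and on its version for
the Bernoulli series of Szenes \cite{sz}, due to Boysal-Vergne
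\cite{bv}.

Section 7 extends the arithmetic part of Witten's volume formula
\cite{wi:qg} to observables.  For instance, the mean of any product of
traces over the moduli space of flat $SU(n)$-connections is a Laurent
polynomial in $\pi^2$ with rational coefficients.  Section 8 works out
an example, and an appendix contains the non-stationary phase estimate.

The stationary phase series are defined here by finite-dimensional
oscillatory integrals; I do not identify them with Feynman diagrams in
a continuum gauge.  The four-dimensional question raised in \cite{wo}
is not addressed.

\section{The Yang-Mills integral}

\subsection{Notation}

Let $K$ be a compact connected Lie group, $\kk$ its Lie algebra and
$\g = \kk \otimes \C$.  An invariant inner product identifies $\kk$
with $\kk^*$.  Let $\ttt$ be a Cartan subalgebra, $r$ its dimension,
$\ttt_+$ a closed chamber, $W$ the Weyl group and $\Lambda \subset
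\ttt$ the kernel of $\exp$.  A weight $\lambda \in \Lambda^*$ gives the
character $\exp v \mapsto e^{2\pi i(\lambda,v)}$.  Put $P = \Lambda^* +
\rho$, where $\rho$ is half the sum of the positive roots, and let
$P_{++}$ be the set of strictly dominant elements of $P$.  For $\lambda
\in P_{++}$ let $V_\lambda$ be the irreducible representation of
highest weight $\lambda - \rho$.  It has character $\chi_\lambda$ and
dimension
$$ d(\lambda) = \prod_{\alpha>0}
 (\lambda,\alpha^\vee)/(\rho,\alpha^\vee). $$
We set $V_{w\lambda} = V_\lambda$ for $w \in W$.  Haar measures have
mass one.

Let $j$ be the invariant analytic function on $\kk$ whose restriction
to $\ttt$ is $\prod_{\alpha>0} \sin(\pi(\alpha,v))/\pi(\alpha,v)$.  For
an invariant Schwartz function $u$ on $\kk$ let $\hat u(\lambda) = \int
u(\zeta) e^{-2\pi i(\lambda,\zeta)} d\zeta$.  Kirillov's formula says
that $j(\zeta)\chi_\lambda(\exp\zeta)/d(\lambda)$ is the mean of
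$e^{2\pi i(\cdot,\zeta)}$ over the orbit $K\lambda$.  Therefore the
measure $\exp_*(j u\, d\zeta)$ has the smooth density
\begin{equation} \label{wrap}
 p[u] = \sum_{\lambda \in P_{++}} d(\lambda) \hat u(\lambda)
 \chi_\lambda ,
\end{equation}
as in Dooley-Wildberger \cite{dw}.  The Gaussian
$$ g_t(\zeta) = (2\pi/t)^{\dim \kk/2} e^{-2\pi^2|\zeta|^2/t} $$
has $\hat g_t(\lambda) = e^{-t|\lambda|^2/2}$, so $p[g_t]$ is the heat
kernel of $K$ up to the factor $e^{-t|\rho|^2/2}$.  We write $\gamma_t$
for the corresponding Gaussian on $\ttt$.

\subsection{Observables and critical sets}

Let $X$ be a closed connected oriented surface of area one.  Let
$\Gamma \subset X$ be a graph, with at least one edge, whose complement
is a union of open discs.  Denote by $\Gamma_0,\Gamma_1,\Gamma_2$ the
sets of vertices, oriented edges and faces, and by $a_f > 0$ the area
of the face $f$.  For $h \in \A := K^{\Gamma_1}$ let $h_f$ be the
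holonomy around $f$, starting from a chosen corner at the vertex
$x(f)$.

An {\em observable} is a finite sum of products of matrix coefficients
on $\A$.  Any product of Wilson loops lying in $\Gamma$ is an
observable.  Its {\em Yang-Mills integral} at coupling $\eps > 0$ is
$$ Z_\eps(\psi) = \int_\A \psi(h) \prod_{f \in \Gamma_2}
 p[g_{\eps a_f}](h_f)\, dh .$$
The expectation of $\psi$ in the Yang-Mills measure of \cite{le:ym} is
$Z_\eps(\psi)/Z_\eps(1)$.  All topological types of bundle are
included.

For $\xi \in \ttt_+$ let $C_\xi$ be the set of $h \in \A$ for which
there are elements $\eta_x \in K\xi$, $x \in \Gamma_0$, parallel along
the edges, with
$$ h_f = \exp(a_f \eta_{x(f)}), \qquad f \in \Gamma_2 .$$
These are the holonomies of the Yang-Mills connections with curvature
conjugate to $\xi$, see Atiyah-Bott \cite{ab}.  Their action is
$S(\xi) = 2\pi^2|\xi|^2$.  Let
$$ \Xi = \{ \xi \in \ttt_+,\ C_\xi \neq \emptyset \} .$$
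If $h \in C_\xi$, then after a gauge transformation all $h_e$ lie in
the stabilizer $K_\xi$.  Multiplying over the faces shows that $\exp
\xi$ lies in the finite center of $[K_\xi,K_\xi]$.  Hence $\Xi$ is
closed and discrete.

Unstable critical sets cannot be isolated in the Euclidean integral,
but they can be in the oscillatory one.  For $\beta \in
C_0^\infty(\kk)^K$, smooth $\psi$, and $\eps \neq 0$ with
$\operatorname{Re}\eps \ge 0$, define
\begin{equation} \label{cut}
 Z^\beta_\eps(\psi) = \int_\A \psi(h) \prod_f
 p[\beta(\cdot/a_f)\, g_{\eps a_f}](h_f)\, dh .
\end{equation}
Thus $\beta$ is a cutoff on the curvature of each face.  Powers of
$\eps$ are taken on the principal branch.

\subsection{The localization theorem}

Call a series in $\C((\eps^{1/2}))$ {\em Borel summable} if it is the
asymptotic expansion, as $\eps \to 0^+$, of a function
\begin{equation} \label{borel}
 \eps^{-N/2} \int_0^\infty e^{-s/\eps}\, b(\sqrt{s})\, ds ,
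\end{equation}
where $N \in \Z$ and $b$ is real-analytic on $[0,\infty)$ and of
polynomial growth.  By Lemma \ref{sums} the series determines the
function, which is called its {\em Borel sum}.

\begin{theorem} \label{main}
Let $\psi$ be an observable.  For each $\xi \in \Xi$ there is a series
$\hat Z_\xi(\psi) \in \C((\eps^{1/2}))$ with the following properties.
\begin{enumerate}
\item (Locality) Suppose that $\beta = 1$ near $K\xi$, and that
$\supp\beta$ contains no other point of $\Xi$.  Let $\psi'$ be any
smooth function equal to $\psi$ near $C_\xi$.  As $\eps \to 0$ along
the positive imaginary axis,
$$ Z_\eps^\beta(\psi') \sim e^{-S(\xi)/\eps} \hat Z_\xi(\psi) .$$
\item (Summability) $\hat Z_\xi(\psi)$ is Borel summable.  If $\xi$ is
central, it converges to its Borel sum for every $\eps > 0$.
\item (Exactness) For every $\eps > 0$,
$$ Z_\eps(\psi) = \sum_{\xi \in \Xi} e^{-S(\xi)/\eps}\,
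 \mathcal{B}\hat Z_\xi(\psi)(\eps) ,$$
where $\mathcal{B}$ denotes the Borel sum.  The sum over $\Xi$
converges absolutely.
\end{enumerate}
\end{theorem}

\begin{corollary} \label{flat}
Let $S_1$ be the least non-zero value of $S$ on $\Xi$.  The series
$\hat Z_0(\psi)$ converges, and for some $N$
$$ Z_\eps(\psi) = \hat Z_0(\psi)(\eps) + O(\eps^{-N} e^{-S_1/\eps}),
 \qquad \eps \to 0^+ .$$
\end{corollary}

\noindent Both are proved in Section 6.

\section{Rationality of the amplitudes}

\subsection{The character expansion}

The weights in $Z_\eps$ and $Z^\beta_\eps$ are gauge invariant.  By
averaging and linearity we may assume that $\psi$ is a {\em spin
network}.  This means that there are representations $U_e$ for the
edges and invariant tensors $\iota_x$ for the vertices, and that
$\psi(h)$ is the contraction of the $\iota_x$ with the operators $h_e$
on $U_e$.  For $\lambda_\bullet \in P_{++}^{\Gamma_2}$ define the {\em
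amplitude}
$$ A(\lambda_\bullet) = \prod_f d(\lambda_f) \int_\A \psi(h) \prod_f
 \chi_{\lambda_f}(h_f)\, dh .$$
It has polynomial growth.  Extend $A$ to $P^{\Gamma_2}$ so that it is
invariant under the diagonal action of $W$, and zero unless all the
$\lambda_f$ lie in one open chamber.

Let $f,f'$ be the faces on the two sides of an edge $e$, with $h_e$
occurring in $h_f$ and $h_e^{-1}$ in $h_{f'}$.  Possibly $f = f'$.
Integration over $h_e$ projects onto the invariants in $U_e \otimes
V_{\lambda_f} \otimes V_{\lambda_{f'}}^*$.  The projection is $\sum_i
\Phi_i \otimes \Phi^i$, where $\Phi_i,\Phi^i$ are bases of
\begin{align*}
 H_e &= \Hom_\g(V_{\lambda_{f'}}, V_{\lambda_f} \otimes U_e), \\
 H_e' &= \Hom_\g(V_{\lambda_f} \otimes U_e, V_{\lambda_{f'}})
 = \Hom_\g(V_{\lambda_f}, V_{\lambda_{f'}} \otimes U_e^*)
\end{align*}
dual under the trace of the composition.  One of these spaces is
attached to each end of $e$.  Composing the maps around a vertex $x$
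and contracting with $\iota_x$ gives an endomorphism of
$V_{\lambda_{f(x)}}$, for a chosen face $f(x)$ at $x$.  The integral
over $\A$ is the sum, over all choices of basis elements, of the
product of the traces of these endomorphisms.

All the endomorphisms just mentioned are scalars.  Let
$N(\lambda_\bullet)$ be the contraction obtained by using these scalars
in place of their traces, both at the vertices and in the pairings
$H_e \times H_e' \to \C$.  Then
\begin{equation} \label{AN}
 A(\lambda_\bullet) = N(\lambda_\bullet) \prod_f d(\lambda_f) \prod_x
 d(\lambda_{f(x)}) \prod_e d(\lambda_{f'(e)})^{-1} .
\end{equation}
Since $X$ has even Euler characteristic, \eqref{AN} holds in every
chamber.  Note that $N$ can be defined with the $V_{\lambda_f}$
replaced by any highest weight modules for which the edge pairings are
perfect.

If $H_e \neq 0$ then $\lambda_{f'} - \lambda_f$ is a weight of $U_e$.
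Fix a face $f_0$.  It follows that $A$ is supported on the tuples
$\lambda_f = \lambda + \delta_f$, where $\lambda \in P$ and $\delta$
runs over a finite subset of $(\Lambda^*)^{\Gamma_2}$ with
$\delta_{f_0} = 0$.  Write $A_\delta(\lambda)$ and $N_\delta(\lambda)$
for the values of $A$ and $N$ at such a tuple.  By \eqref{wrap},
\begin{equation} \label{expand}
 \int_\A \psi \prod_f p[u_f](h_f)\, dh = \frac{1}{\# W} \sum_\delta
 \sum_{\lambda \in P} A_\delta(\lambda) \prod_f
 \hat u_f(\lambda + \delta_f) .
\end{equation}

\subsection{Piecewise rational functions}

A {\em root form} is a function $(\cdot,\alpha^\vee) - m$ with $\alpha$
a root and $m \in \Z$.  A {\em flat} is a non-empty affine subspace of
$\ttt$ cut out by root forms; this includes $\ttt$ itself.  A function
on $P$ is {\em piecewise rational} if for every flat $L$ it agrees on
$L \cap P$, outside finitely many proper subflats, with a polynomial
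divided by a product of root forms that are not identically zero on
$L$.

\begin{proposition} \label{rational}
Each $A_\delta$ is piecewise rational.
\end{proposition}

Fix a flat $L$ meeting $P$, and let $R_L$ be the set of roots that are
constant on $L$.  Choose $n$ large in terms of $L$, $\delta$ and the
$U_e$.  Call $\lambda \in L \cap P$ {\em deep} if
$|(\lambda,\alpha^\vee)| > n$ for all $\alpha \notin R_L$.  The other
points lie in finitely many proper subflats.  For deep $\lambda$, only
the roots in $R_L$ can prevent the $\lambda + \delta_f$ from lying in
one open chamber.  So either $A_\delta$ vanishes at all deep points, or
the $\lambda+\delta_f$ lie in one open chamber for all deep $\lambda$.
Assume the latter.  The deep points in a given chamber, if there are
any, are Zariski dense in $L$.  The Proposition therefore follows from
\eqref{AN} and the next two lemmas.

\begin{lemma} \label{onechamber}
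At the deep points in any one chamber, $N_\delta$ is given by a
rational function on $L$ whose denominator is a product of root forms.
\end{lemma}

\begin{proof}
After applying an element of $W$ the chamber is $\ttt_+$.  We may
assume that $n$ exceeds the values on $L$ of the coroots of $R_L$.  A
positive coroot of $R_L$ is then a sum of simple coroots whose values
at a deep point are less than $n$, and these belong to $R_L$.  So $R_L$
is generated by a set $I$ of simple roots.

For $\lambda$ in the complexification $L_\C$, let $M_f$ be the
parabolic Verma module for $I$ of highest weight $\lambda + \delta_f -
\rho$.  The facts used about these modules are in \cite[Chapters 3 and
9]{hu}.  As a module for the negative nilpotent subalgebra $M_f$ does
not depend on $\lambda$, and $\g$ acts on it polynomially in $\lambda$.
Define $H_e,H_e'$ using the $M_f$.  Each is a space of highest weight
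vectors of a given weight, hence the kernel of a finite matrix that is
polynomial in $\lambda$.  The vertex scalars and edge pairings are
computed on highest weight vectors using only the negative nilpotent
subalgebra, so they are restrictions of fixed multilinear forms.  Let
$\Omega \subset L_\C$ be the Zariski open set on which all the kernels
have their generic dimension and all the edge pairings are perfect.
The contraction is a regular function $N_L$ on $\Omega$.

Suppose that $(\lambda,\alpha^\vee) \notin \Z$ for every $\alpha \notin
R_L$.  Then the integral Weyl group of $\lambda$ is the group $W_I$
generated by $I$.  The module $M_f \otimes U_e$ is filtered by
parabolic Verma modules, and $M_{f'}$ occurs $m_e$ times, where $m_e$
is the corresponding tensor product multiplicity for the Levi
subalgebra.  This number does not depend on $\lambda$.  A $W_I$-orbit
contains at most one strictly $I$-dominant element.  By the linkage
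principle, therefore, the modules in the filtration are simple and
non-isomorphic ones lie in different blocks.  They have no
self-extensions in category $\mathcal{O}$, so $M_f \otimes U_e$ is
semisimple.  Hence $\dim H_e = \dim H_e' = m_e$ and the pairing is
perfect.  Such $\lambda$ are Zariski dense, so $m_e$ is the generic
dimension and they all lie in $\Omega$.  Thus $L_\C - \Omega$ is
covered by the zero sets of the non-constant root forms.  These are
countably many, so each irreducible component of $L_\C - \Omega$ lies
in one of them.  This shows that $N_L$ has a denominator of the
required kind.

Now let $\lambda \in P$ be deep and dominant.  The kernel of $M_f \to
V_{\lambda_f}$ is generated by vectors of weights $\lambda_f - \rho -
(\lambda_f,\alpha^\vee)\alpha$, for simple $\alpha \notin I$.  For $n$
large it therefore misses the weight spaces that enter into $H_e$ and
$H_e'$.  So these spaces are the same for the $M_f$ as for the
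$V_{\lambda_f}$, compatibly with composition, and the pairings are
perfect.  By Weyl's character formula
\begin{equation} \label{klimyk}
 \dim H_e = \sum_{w \in W} \sgn(w) \dim U_e(w\lambda_{f'} - \lambda_f),
\end{equation}
where $U_e(\cdot)$ denotes a weight space.  For $n$ large only $w \in
W_I$ contribute, and the sum is $m_e$.  Hence $\lambda \in \Omega$ and
$N_\delta(\lambda) = N_L(\lambda)$.
\end{proof}

\begin{lemma} \label{allchambers}
There is a single rational function on $L$ that agrees with $N_\delta$
at the deep points of all chambers, outside a proper Zariski closed
subset of $L$.
\end{lemma}

\begin{proof}
The idea is to express everything through the center of the enveloping
algebra $\U$ of $\g$, whose action does not involve a choice of
chamber.  We regard central elements as $W$-invariant polynomials.

Let $E_f$ be the irreducible representation with extremal weight
$\delta_f$, and let $\lambda$ be deep.  Since $\lambda$ and $\lambda_f$
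lie in the same open chamber, $|w\lambda_f - \lambda| > |\delta_f|$ for
$w \neq 1$, so $w\lambda_f - \lambda$ is not a weight of $E_f$.  As in
\eqref{klimyk}, $V_{\lambda_f}$ occurs exactly once in $V_\lambda
\otimes E_f$.  The other summands have the form $V_{\lambda+\eta}$ for
weights $\eta \neq \delta_f$ of $E_f$, and no such $\lambda + \eta$ is
conjugate to $\lambda_f$.  Choose central elements $z_\eta$ separating
$\lambda+\eta$ from $\lambda+\delta_f$ at one deep point.  Wherever its
denominator is non-zero,
$$ \Pi_f = \prod_{\eta \neq \delta_f}
 \frac{z_\eta - z_\eta(\lambda+\eta)}
 {z_\eta(\lambda+\delta_f) - z_\eta(\lambda+\eta)} $$
acts on $V_\lambda \otimes E_f$ as the projection onto
$V_{\lambda_f}$.  We view $\Pi_f$ as an element of $(\U \otimes \End
E_f)^K$ with coefficients in the function field $\C(L)$.

The map $\U \to \End V_\lambda$ is onto, and $K$ is compact.  Hence
$H_e$ is spanned by the maps
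$$ \Pi_f\, y\, \Pi_{f'}, \qquad y \in
 (\U \otimes \Hom(E_{f'}, E_f \otimes U_e))^K ,$$
and similarly for $H_e'$.  The partial trace over $E_f$ of an element
of $(\U \otimes \End E_f)^K$ is central.  Its trace on $V_\lambda
\otimes E_f$ is therefore $\dim V_\lambda$ times a fixed polynomial in
$\lambda$.  Moreover $\dim V_\lambda/\dim V_{\lambda_f} =
d(\lambda)/d(\lambda_f)$ in every chamber.  It follows that the vertex
scalars and edge pairings of the spanning maps are given by elements of
$\C(L)$ that do not depend on the chamber.

The pairing for $e$ has rank at most $\dim U_e$ at deep points, hence
also over $\C(L)$.  Choose a non-zero minor of maximal size.  At a deep
point where this minor and the $\Pi_f$ are defined and the minor is
non-zero, all larger minors vanish, so the corresponding maps are bases
of $H_e$ and $H_e'$.  Computing $N_\delta$ in these bases gives the
required rational function.
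\end{proof}

\subsection{The Fourier transform}

Fix a basis of the lattice of central elements in $\Lambda$.  Let
$b_1,\ldots,b_r$ be a basis of $\ttt$ consisting of these vectors and
of coroots.  The numbers $(\lambda,b_i)$ are integers for $\lambda \in
P$.  An {\em elementary function} on $P$ is a product $\prod_i
q_i((\lambda,b_i))$, for some such basis, in which each $q_i(y)$ is one
of
$$ y^k \ \ (k \ge 0), \qquad (y-m)^{-k} \ \ (k \ge 1), \qquad
 1_{\{y = m\}} .$$
Here $m \in \Z$, the second function is taken to be zero at $m$, and
only the first is allowed if $b_i$ is central.

\begin{lemma} \label{partial}
A piecewise rational function is a finite linear combination of
elementary functions.  If its values are rational, the coefficients may
be chosen rational.
\end{lemma}

\begin{proof}
Elementary functions are piecewise rational.  Cover the support by
finitely many flats that meet $P$, and let $L$ be one of largest
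dimension.  Consider the rational function on $L$.  If the
differentials of the distinct root forms $\ell_j$ in its denominator
are dependent, there is a relation $\sum c_j \ell_j = c$ on $L$.  If $c
\neq 0$, multiply by $\sum c_j\ell_j/c$.  If $c = 0$ and $c_1 \neq 0$,
multiply by $-\sum_{j>1} c_j\ell_j/c_1\ell_1$.  Repeating this removes
one of the forms from each term.  We reach a sum of terms whose
denominators involve independent forms only.

For each term, complete the coroots of these forms and of a minimal set
of equations for $L$ to a basis $b_i$, and expand the numerator in the
resulting coordinates.  This gives a combination of elementary
functions that is supported on $L$ and agrees with the given function
there outside finitely many proper subflats.  Subtract it and use
induction.  For the last statement, note that a polynomial with
rational values on a Zariski dense set of rational points has rational
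coefficients.
\end{proof}

Define tempered distributions on $\ttt$ by
$$ \mu_\delta(v) = \sum_{\lambda \in P} A_\delta(\lambda)
 e^{-2\pi i(\lambda,v)} .$$
They play the role of the Duistermaat-Heckman distribution in
\cite{wo}.  Write $v = \sum x_i(v) b_i$, and let $\Lambda_b \subset
\Lambda$ be the lattice spanned by the $b_i$.  The indicator function
of $P$ in $\Lambda_b^*$ is the mean of $e^{2\pi i(\lambda-\rho,\kappa)}$
over $\kappa \in \Lambda/\Lambda_b$.  So an elementary function has
Fourier series
\begin{equation} \label{product}
 \frac{1}{[\Lambda:\Lambda_b]} \sum_{\kappa \in \Lambda/\Lambda_b}
 e^{-2\pi i(\rho,\kappa)} \prod_{i=1}^r \phi_i(x_i(v-\kappa)),
\end{equation}
where $\phi_i(x) = \sum_{y \in \Z} q_i(y) e^{-2\pi i y x}$.  In the
three cases $\phi_i$ is
\begin{equation} \label{three}
 (-2\pi i)^{-k} \sum_{l \in \Z} \delta^{(k)}(x-l), \qquad
 - \frac{(-2\pi i)^k}{k!} e^{-2\pi i m x} B_k(\{x\}), \qquad
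 e^{-2\pi i m x} .
\end{equation}
Here $\delta^{(k)}$ is a derivative of the Dirac mass, $B_k$ is the
Bernoulli polynomial and $\{x\}$ is the fractional part.  By
Proposition \ref{rational} and Lemma \ref{partial}, $\mu_\delta$ is a
finite linear combination of the distributions \eqref{product}.

\section{Localization for periodic splines}

\subsection{Conical distributions}

An {\em exponential polynomial} is a finite sum of products of
polynomials and unitary characters.  A distribution on $\ttt$ is {\em
polarized at $\xi$} if it is a finite sum of derivatives of measures
$e(w)\,dw$ on cones $\xi + C$.  Here $e$ is an exponential polynomial,
$C$ is a simplicial cone of any dimension, and $(\xi,w) \ge 0$ for $w
\in C$.  On the support of such a distribution
\begin{equation} \label{far}
 |v|^2 \ge |\xi|^2 + |v - \xi|^2 .
\end{equation}

Let $H_\pm$ be the indicator functions of the two half-lines.  Let $\G
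= \G_- \oplus \G_0 \oplus \G_+$ be the space of distributions on $\R$
of the form
$$ \phi = e_- H_- + \nu + e_+ H_+ ,$$
where $e_\pm$ are exponential polynomials and $\nu$ is supported at
$0$.  Define
$$ \pi^+ \phi = \phi - e_-, \qquad \pi^0 \phi = \phi, \qquad
 \pi^- \phi = \phi - e_+ .$$
Then $\pi^\pm$ is a projection onto $\G_0 \oplus \G_\pm$ that kills
exponential polynomials.  A {\em spline} is a distribution $\phi$ on
$\R$ that agrees near each point $x$ with the translate to $x$ of an
element of $\G$.  We denote this translate by $[\phi]_x$, and let the
projections act on it with center $x$.

\subsection{The decomposition}

\begin{theorem} \label{spline}
Let $b_1,\ldots,b_r$ be a basis of $\ttt$ with coordinates $x_i$, and
let $\mu = \prod \phi_i(x_i)$.  Suppose that each $\phi_i$ is a spline
of period one that is smooth outside a coset of $\Z$.  For $\xi \in
\ttt$ put
$$ \mu_\xi = \prod_{i=1}^r \pi^{\sgn(\xi,b_i)} [\phi_i]_{x_i(\xi)} .$$
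\begin{enumerate}
\item $\mu_\xi$ is polarized at $\xi$.  It is zero unless $\xi$ lies in
a fixed finite union of affine lattices in subspaces of $\ttt$.  There
are $c,N$ independent of $\xi$ such that for Schwartz functions $u$
$$ |(\mu_\xi,u)| \le c \sup_{|v| \ge |\xi|,\ |l| \le N}
 (1+|v|)^N |\partial^l u(v)| .$$
\item Near $\xi$, the difference $\mu - \mu_\xi$ is a finite sum of
products, each with a smooth factor in some variable $x_i$ such that
$(\xi,b_i) \neq 0$.
\item $\mu = \sum_\xi \mu_\xi$ as tempered distributions.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $x_i = x_i(\xi)$ and $\eta_i = (\xi,b_i)$.

(a) The $i$-th factor is supported on the side of $x_i$ given by the
sign of $\eta_i$, when $\eta_i \neq 0$.  So $\mu_\xi$ is polarized.  If
$\mu_\xi \neq 0$ then for each $i$ either $\eta_i = 0$ or $x_i$ lies in
the singular coset of $\phi_i$.  For each choice of alternatives these
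conditions define an affine lattice.  By periodicity the translates of
the $\mu_\xi$ to the origin form a bounded subset of a
finite-dimensional space.  With \eqref{far} this gives the estimate.

(b) The $i$-th factor differs from $[\phi_i]_{x_i}$ by an exponential
polynomial, which is zero if $\eta_i = 0$.  Now expand the product.

(c) By (a) the sum is locally finite and converges in the space of
tempered distributions.  Let $\nu = \mu - \sum \mu_{\xi'}$.  Near any
point $\xi$, each of $\mu$, $\mu_{\xi'}$, $\nu$ agrees with a unique
element of $\G^{\otimes r}$ centered at $\xi$.  Let $\pi_\xi$ be the
operation of taking this element and applying $\bigotimes
\pi^{\sgn\eta_i}$.  Then $\pi_\xi \mu = \pi_\xi \mu_\xi = \mu_\xi$.

We claim that $\pi_\xi \mu_{\xi'} = 0$ for $\xi' \neq \xi$.  In the
evident notation
$$ \sum_i (x_i - x_i')(\eta_i - \eta_i') = |\xi - \xi'|^2 > 0 ,$$
so some summand is positive.  By symmetry suppose $x_i > x_i'$ and
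$\eta_i > \eta_i'$.  The $i$-th factor of $\mu_{\xi'}$ is an
exponential polynomial near $x_i$.  If $\eta_i > 0$, it is killed by
$\pi^+$.  If $\eta_i \le 0$, then $\eta_i' < 0$, and the factor
vanishes to the right of $x_i'$.  This proves the claim.  Hence
$\pi_\xi \nu = 0$ for every $\xi$.

Suppose $\nu \neq 0$, and let $\xi$ be a point of its support closest
to the origin.  Near $\xi$ write $\nu = \sum \nu_\sigma$, where $\sigma
\in \{-,0,+\}^r$ and $\nu_\sigma \in \bigotimes \G_{\sigma_i}$.  Let
$C_\sigma$ be the closed cone generated by the $\sigma_i b_i$.  Among
the cones with $\nu_\sigma \neq 0$ consider a maximal one.  Only
$\nu_\sigma$ contributes along its relative interior, and its
coefficients there are analytic and not all zero.  So near $\xi$ the
support of $\nu$ contains $\xi + C_\sigma$ for the maximal cones, and
hence whenever $\nu_\sigma \neq 0$.  The support misses the open ball
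of radius $|\xi|$, so $\sigma_i \eta_i \ge 0$ for all $i$ and all such
$\sigma$.  But then $\pi_\xi \nu = \nu$ near $\xi$, a contradiction.
\end{proof}

\section{Pairing with Gaussians}

\subsection{Borel sums}

\begin{lemma} \label{sums}
The functions \eqref{borel} form a vector space, which is closed under
multiplication by $\eps^{\pm 1/2}$ and by $e^{-q\eps}$ for $q \ge 0$.
Each is determined by its asymptotic expansion.
\end{lemma}

\begin{proof}
The functions $\eps^{1/2}$ and $\eps e^{-q\eps}$ are the transforms
$\int_0^\infty e^{-s/\eps}(\cdot)\,ds$ of $(\pi s)^{-1/2}$ and of the
Bessel function $J_0(2\sqrt{qs})$.  The convolutions of these with
$b(\sqrt s)$ are
$$ \sqrt{s} \int_0^1 \frac{b(\sqrt{st})\,dt}{\sqrt{\pi(1-t)}}, \qquad
 s \int_0^1 b(\sqrt{st})\, J_0\big(2\sqrt{qs(1-t)}\big)\, dt .$$
Both are analytic in $\sqrt s \in [0,\infty)$ and of polynomial growth.
In particular $N$ in \eqref{borel} can be increased at will, and the
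first statement follows.  For given $N$ the expansion determines the
Taylor series of $b$ at $0$ by Watson's lemma, hence $b$ itself.
\end{proof}

\subsection{Integrals over cones}

\begin{proposition} \label{cone}
Let $\nu$ be polarized at $\xi$.
\begin{enumerate}
\item $e^{S(\xi)/\eps}(\nu,\gamma_\eps)$ is the Borel sum of a series
$\hat\nu$.  If the cones of $\nu$ are orthogonal to $\xi$, then
$\hat\nu$ converges to this function for all $\eps > 0$.
\item If $\chi \in C_0^\infty(\ttt)$ equals a constant $c$ near $\xi$,
then $(\nu,\chi\gamma_\eps) \sim c\, e^{-S(\xi)/\eps} \hat\nu$ as $\eps
\to 0$ along the positive imaginary axis.
\end{enumerate}
\end{proposition}

\begin{proof}
The derivatives of $\gamma_\eps$ are multiples of it by polynomials in
$v$ and $1/\eps$.  So it suffices to consider
$$ I(u) = \int_C u(w) e^{-2\pi^2 s(w)/\eps} dw, \qquad
 s(w) = 2(\xi,w) + |w|^2 ,$$
where $u$ is an exponential polynomial in (a), and $u \in C_0^\infty$
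in (b).  The case $C = \{0\}$ is trivial.  Otherwise put
$$ b(\sigma) = \int_{w \in C,\ s(w) \le \sigma^2} u(w)\, dw ,\qquad
 \text{so that} \quad
 I(u) = \int_0^\infty e^{-2\pi^2\sigma^2/\eps} b'(\sigma)\, d\sigma .$$
Since $s(w) \ge |w|^2$, the function $b$ has polynomial growth, and its
germ at $0$ depends only on the germ of $u$ at $0$.

We claim that $b$ is analytic on $[0,\infty)$ if $u$ is, and smooth if
$u$ is.  For a unit vector $\theta \in C$, the condition $s(t\theta)
\le \sigma^2$ reads
$$ t \le \sqrt{(\xi,\theta)^2 + \sigma^2} - (\xi,\theta) .$$
This proves the claim for $\sigma > 0$.  Near $\sigma = 0$ write $C =
C' + C''$, where $C'$ is generated by the edges orthogonal to $\xi$ and
$C''$ by the others.  Put $w = ty + t^2z$, with $(y,z)$ in the compact
set of points of $C' \times C''$ at which $|y|^2 + 2(\xi,z) = 1$.  Then
$dw$ is $t^{k-1}dt$ times a finite measure on this set, where $k = \dim
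C' + 2\dim C''$, and
$$ \sqrt{s(w)} = t \sqrt{1 + 2t(y,z) + t^2|z|^2} .$$
Small values of $s(w)$ force $t$ to be small, and this equation can be
solved for $t$ as an analytic function of $\sqrt{s(w)}$, uniformly in
$(y,z)$.  The claim follows.

In case (a), integration by parts puts $I(u)$ in the form
\eqref{borel}.  If $C$ is orthogonal to $\xi$, the substitution $w
\mapsto \sqrt\eps\, w$ shows that $I(u)$ is an entire function of
$\sqrt\eps$.  In case (b), $b'$ is smooth with compact support.
Stationary phase on the half-line gives
$$ I(u) \sim \sum_{l \ge 0} \frac{b^{(l+1)}(0)}{2\, l!}\,
 \Gamma\Big(\frac{l+1}{2}\Big) \Big(\frac{\eps}{2\pi^2}\Big)^{(l+1)/2}.$$
Watson's lemma gives the same formula for the expansion in (a).  Since
only the germ of $u$ at $0$ enters, (b) follows.
\end{proof}

\section{Proof of the localization theorem}

\subsection{The contributions}

Put $\bar\delta = \sum a_f\delta_f$ and $q_\delta = \sum a_f|\delta_f -
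\bar\delta|^2$, so that
$$ \sum_f a_f |\lambda + \delta_f|^2 = |\lambda + \bar\delta|^2 +
 q_\delta .$$
Let $e_\delta(v) = e^{-2\pi i(\bar\delta,v)}$.  Then \eqref{expand}
becomes
$$ Z_\eps(\psi) = \frac{1}{\# W} \sum_\delta e^{-\eps q_\delta/2}
 (\mu_\delta, e_\delta\gamma_\eps) .$$
Write $\mu_\delta$ as a combination of the products in \eqref{product},
and apply Theorem \ref{spline} to each.  We obtain $\mu_\delta =
\sum_{\xi \in \ttt} \mu_{\delta,\xi}$.  For {\em any} $\xi \in \ttt_+$
define
\begin{equation} \label{contrib}
 Z_{\xi,\eps} = \frac{1}{\# W} \sum_\delta e^{-\eps q_\delta/2}
 \sum_{\xi' \in W\xi} (\mu_{\delta,\xi'}, e_\delta\gamma_\eps) .
\end{equation}
By Theorem \ref{spline} (a) and (c), $Z_\eps(\psi) = \sum_{\xi \in
\ttt_+} Z_{\xi,\eps}$.  The number of non-zero terms with $|\xi| \le R$
grows polynomially in $R$, and for $\eps$ in a bounded interval
\begin{equation} \label{tail}
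 |Z_{\xi,\eps}| \le c\, \eps^{-N} (1+|\xi|)^N e^{-S(\xi)/\eps} .
\end{equation}

The distributions $e_\delta \mu_{\delta,\xi'}$ are polarized at $\xi'$.
By Proposition \ref{cone} (a) and Lemma \ref{sums},
$e^{S(\xi)/\eps}Z_{\xi,\eps}$ is the Borel sum of a series.  This
series is our $\hat Z_\xi(\psi)$.  For central $b_i$ the factor
$\phi_i$ is supported at points, so the cones that occur are generated
by coroots up to sign.  If $\xi$ is central they are orthogonal to
$\xi$, and the series converges.  This proves (b).

\subsection{Comparison with stationary phase}

Let $\xi \in \ttt_+$ be arbitrary, and let $\beta$ equal one near
$K\xi$ and have small support.  Let $\eps = i\hbar$ with $\hbar \to
0^+$.  In \eqref{expand} take $u_f = \beta(\cdot/a_f) g_{\eps a_f}$,
and write the product of Fourier transforms as an integral over
$(\zeta_f) \in \kk^{\Gamma_2}$.  Substitute
$$ \zeta_f = a_f(v + y_f), \qquad v \in \ttt, \quad y \in Y := \Big\{ y
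 \in \kk^{\Gamma_2},\ \sum a_f y_f \perp \ttt \Big\} .$$
Then $\sum |\zeta_f|^2/a_f = |v|^2 + \sum a_f|y_f|^2$, and
$(\lambda,\sum\zeta_f) = (\lambda,v)$ for $\lambda \in \ttt$.  Let
$\gamma_\eps^Y$ be the Gaussian on $Y$ for the norm $\sum a_f|y_f|^2$.
We find
\begin{gather*}
 Z_\eps^\beta(\psi) = \frac{1}{\# W} \sum_\delta
 (\mu_\delta, e_\delta \chi_\delta \gamma_\eps), \\
 \chi_\delta(v) = \int_Y \gamma_\eps^Y(y) \prod_f \beta(v+y_f)
 e^{-2\pi i a_f(\delta_f,y_f)}\, dy .
\end{gather*}
The functions $\chi_\delta$ are supported in a fixed compact set.  By
stationary phase at $y = 0$,
$$ \chi_\delta \sim \sum_{l \ge 0} \eps^l \chi_{\delta,l} $$
in $C^\infty(\ttt)$, where the $\chi_{\delta,l}$ are supported in $\ttt
\cap \supp\beta$.  Near $W\xi$, where $\beta = 1$, they are constant
and the series is that of $e^{-\eps q_\delta/2}$.  Pairing with
$\mu_\delta e_\delta \gamma_\eps$ loses only a fixed power of $\hbar$,
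so we may argue term by term.

The set $\ttt \cap \supp\beta$ is a union of small neighborhoods of the
points $\xi' \in W\xi$.  On such a neighborhood, Theorem \ref{spline}
(b) writes $\mu_\delta - \mu_{\delta,\xi'}$ as a sum of products, each
with a smooth factor in a direction $b_i$ such that $(v,b_i) \neq 0$.
The phase of $\gamma_\eps$ is non-stationary in that direction, so
these products contribute $O(\hbar^\infty)$.  Proposition \ref{cone}
(b) applies to the remaining term $\mu_{\delta,\xi'}$.  Comparing with
\eqref{contrib} gives
\begin{equation} \label{compare}
 Z_\eps^\beta(\psi) \sim e^{-S(\xi)/\eps} \hat Z_\xi(\psi) .
\end{equation}

Suppose $\xi \notin \Xi$.  We may take $\supp\beta$ disjoint from
$\Xi$, and then the left side of \eqref{compare} is $O(\hbar^\infty)$
by Proposition \ref{nonstat} of the appendix.  So $\hat Z_\xi(\psi) =
0$, and $Z_{\xi,\eps} = 0$ by Lemma \ref{sums}.  This proves (c), and
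Corollary \ref{flat} follows from \eqref{tail}.

Finally let $\xi \in \Xi$, and let $\beta$ and $\psi'$ be as in (a).
Replacing $\psi'$ by $\psi$ changes \eqref{cut} by $O(\hbar^\infty)$,
by Proposition \ref{nonstat}.  So does replacing $\beta$, one face at a
time, by a cutoff with smaller support, since the difference of the two
cutoffs vanishes near $\Xi$.  Thus (a) follows from \eqref{compare}.
This completes the proof of Theorem \ref{main}.

\subsection{Further comments}

\begin{enumerate}
\item The decomposition into elementary functions is not unique, but by
part (a) of the theorem the contributions \eqref{contrib} do not depend
on it.
\item On the sphere $\Xi = \Lambda \cap \ttt_+$.  The terms of
\eqref{contrib} for any other $\xi$ must therefore cancel.  The proof
obtains this from locality, with no computation.
\end{enumerate}

\section{The volume formula with observables}

\subsection{Means of trace functions}

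Let $K$ be simply connected and let $X$ have genus $g \ge 2$.  A {\em
rational trace function} on the moduli space of flat $K$-connections is
a polynomial, with rational coefficients, in characters of holonomies.
Let $\Q^{\rm ab}$ be the field generated by the roots of unity.

\begin{theorem} \label{volume}
The mean of a rational trace function with respect to the symplectic
volume lies in $\Q^{\rm ab}[\pi,\pi^{-1}]$.  For $K = SU(n)$ it lies in
$\Q[\pi^2,\pi^{-2}]$.
\end{theorem}

\begin{proof}
Take $\Gamma$ with one vertex, one face and $2g$ edges.  The function
is the restriction to $\{h_f = 1\}$ of a gauge invariant observable
$\psi$ that is defined over $\Q$ for the split form of $K_\C$.  By
\cite{se} its mean is $\lim_{\eps \to 0} Z_\eps(\psi)/Z_\eps(1)$.
Integration over $\A$ is the projection onto invariant functions, which
is defined over $\Q$.  So the amplitudes $A(\lambda)$ are rational.

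Choose the bases of $H_e$ to consist of isometries with orthogonal
images.  The dual bases for the scalar pairing are their adjoints, and
there are at most $\dim U_e$ of them.  Hence $N$ is bounded, and
$|A(\lambda)| \le c\, |d(\lambda)|^{2-2g}$ for regular $\lambda$ by
\eqref{AN}.  This is summable, because $d(\lambda) \ge \prod
(\lambda,\alpha^\vee)$ on $P_{++}$, the product being over simple
roots.  So the Fourier series $\mu$ of $A$ is continuous, and
$Z_\eps(\psi) \to \mu(0)/\# W$.

By Lemma \ref{partial}, $\mu$ is a rational combination of the
distributions \eqref{product}.  Compute $\mu(0)$ as a limit along a
generic ray.  Products containing a factor of the first kind in
\eqref{three} vanish near the punctured ray.  The others involve powers
of $2\pi i$, and Bernoulli polynomials and exponentials $e^{-2\pi imx}$
evaluated at rational points.  Hence $\mu(0) \in \Q^{\rm ab}[\pi]$.
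For $SU(n)$ every basis of coroots generates $\Lambda$, so only $\kappa
= 0$ occurs and $\mu(0) \in \Q[2\pi i]$.  Since $\mu(0)$ is real it
lies in $\Q[\pi^2]$.  Finally $\lim Z_\eps(1) = \sum_{P_{++}}
d(\lambda)^{2-2g}$ is a non-zero rational multiple of
$\pi^{(g-1)(\dim K - r)}$, see \cite{wi:qg}, \cite{za}.
\end{proof}

\section{Examples}

\subsection{The partition function for $SU(2)$ in genus two}

Identify $\ttt$ with $\R$ so that $\Lambda = P = \Z$ and $d(n) = n$.
Then $\Xi = \{0,1,2,\ldots\}$.  For $\psi = 1$ we have $\mu = 2\pi^2
B_2(\{x\})$, and for $k \ge 1$
$$ Z_{k,\eps} = -4\pi^2 \int_k^\infty (x-k)\gamma_\eps(x)\, dx \sim
 - k^{-2} (\eps/2\pi)^{3/2} e^{-2\pi^2k^2/\eps} .$$
The function $b$ in the proof of Proposition \ref{cone} is a multiple
of $(\sqrt{k^2+\sigma^2} - k)^2$, which is not entire.  So $\hat
Z_k(1)$ diverges, and Borel summation cannot be omitted from Theorem
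\ref{main}.  Compare \cite{gp}.

\subsection{A separating loop}

Let $\psi$ be the trace of the holonomy around a simple loop that cuts
the same surface into one-holed tori of areas $a$ and $1-a$.  Then
$$ Z_\eps(\psi) = e^{-\eps a(1-a)/2} \sum_{n \neq 0,-1}
 \frac{e^{-\eps(n+a)^2/2}}{n(n+1)} .$$
The pole at $n = -1$ lies on a translated wall.  The Fourier series of
the amplitudes is
$$ 2e^{\pi i x} \big( \cos \pi x - \pi(1 - 2\{x\}) \sin \pi x \big) ,$$
which is not piecewise polynomial.  The contribution of the flat
connections is obtained by replacing $1 - 2\{x\}$ with $\sgn x - 2x$,
and begins
$$ \hat Z_0(\psi) = 2 - \sqrt{2\pi\eps} + O(\eps) .$$
The mean of $\psi$ over the moduli space is therefore $12/\pi^2$;
integrals of this kind are computed in \cite{fk}.  For $k \ge 1$,
$$ Z_{k,\eps} = -8\pi e^{-\eps a(1-a)/2} \int_k^\infty
 \cos(\pi(1-2a)x) \sin(\pi x)\, \gamma_\eps(x)\, dx .$$
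Its leading term is that of the previous example multiplied by
$2\cos(2\pi ak)$, which is the value of $\psi$ on $C_k$.

\appendix

\section{Non-stationary phase}

\subsection{Concentration on the critical sets}

We use the semiclassical wave front set $WF$ and the functional
calculus for the Laplacian, as in Zworski \cite[Chapters 8 and 14]{zw}.
Trivialize $T^*K$ by left translation.

\begin{lemma} \label{wf}
Let $a > 0$ and $\beta \in C_0^\infty(\kk)^K$.  The family $k_\hbar =
p[\beta(\cdot/a)\, g_{i\hbar a}]$ is tempered and compactly
microlocalized, and
$$ WF(k_\hbar) \subset \{ (\exp a\zeta, 4\pi^2\zeta),\ \zeta \in
 \supp\beta \} .$$
\end{lemma}

\begin{proof}
The coefficient of $\chi_\lambda$ in \eqref{wrap} is an integral over
$\zeta \in \supp\beta$ with phase $2\pi^2a|\zeta|^2/\hbar - 2\pi
a(\lambda,\zeta)$.  It is polynomially bounded, and it is
$O(\hbar^N(1+|\lambda|)^{-N})$ for all $N$ when $\hbar\lambda$ stays
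away from $2\pi\supp\beta$.  The Laplacian acts on $\chi_\lambda$ by
$4\pi^2(|\lambda|^2 - |\rho|^2)$.  So $k_\hbar$ is tempered and
compactly microlocalized, and
$$ |\eta| \le 4\pi^2 \max_{\supp\beta}|\zeta| \qquad \text{for }
 (h,\eta) \in WF(k_\hbar) .$$

Next pair $k_\hbar$ with a plane wave in a chart, using the description
of $p[u]$ as a push-forward under $\exp$.  The phase is non-stationary
unless $h = \exp a\zeta$ and $(d\exp_{a\zeta})^*\eta = 4\pi^2\zeta$ for
some $\zeta \in \supp\beta$.  Since $d\exp_{a\zeta}$ fixes $\zeta$,
this implies that $\eta - 4\pi^2\zeta$ is orthogonal to $\zeta$.

Now split $\beta$ into invariant pieces, on the support of each of
which $|\zeta|$ varies by at most $\tau$.  A point of $WF(k_\hbar)$
lies in the wave front set for one of the pieces.  So we may also
assume that $|\eta| \le 4\pi^2(|\zeta| + \tau)$.  Letting $\tau \to 0$
and using compactness of $\supp\beta$ gives $\eta = 4\pi^2\zeta$.
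\end{proof}

\begin{proposition} \label{nonstat}
Let $\psi$ be smooth, and in \eqref{cut} allow a different cutoff
$\beta_f$ for each face.  Suppose that $\supp\psi$ is disjoint from
$C_\xi$ for every $\xi \in \Xi$ that lies in all the sets
$\supp\beta_f$.  Then the integral at $\eps = i\hbar$ is
$O(\hbar^\infty)$.
\end{proposition}

\begin{proof}
Let $H : \A \to K^{\Gamma_2}$ be the map $h \mapsto (h_f)$.  In charts,
and up to $O(\hbar^\infty)$, each face weight is an integral of plane
waves over an arbitrarily small neighborhood of its wave front set,
with polynomially bounded amplitude.  By Lemma \ref{wf} and
non-stationary phase, the integral is $O(\hbar^\infty)$ unless there
are $h \in \supp\psi$ and $\zeta_f \in \supp\beta_f$ with
$$ h_f = \exp(a_f\zeta_f) \ \text{ for all } f, \qquad
 dH_h^*\big((\zeta_f)_f\big) = 0 .$$
Since $h_f$ fixes $\zeta_f$, parallel transport around $f$ assigns an
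element of $K\zeta_f$ to every corner of $f$.  Vary $h_e$ in a
direction $\theta \in \kk$, based at one end of $e$.  The edge is
traversed once in each direction by the boundaries of the faces.  So
the second equation says that the elements at the two corners adjoining
that end of $e$ have the same inner product with $\theta$, for every
$\theta$.  Hence all corners at a vertex carry the same element, and
these elements are parallel along the edges.  That is, $h \in C_\xi$
for some $\xi$ conjugate to all the $\zeta_f$.  This is excluded by the
hypothesis.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ab} M.~F. Atiyah and R.~Bott.
The Yang-Mills equations over Riemann surfaces.
{\em Phil. Trans. Roy. Soc. London Ser. A}, 308:523--615, 1983.

\bibitem{bv} A.~Boysal and M.~Vergne.
Multiple Bernoulli series, an Euler-MacLaurin formula, and wall
crossings.  arXiv:1008.0263.

\bibitem{dn} N.~V. Dang and E.~Nohra.
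Semiclassical analysis for Yang-Mills random connections on compact
surfaces.  arXiv:2607.19037.

\bibitem{dw} A.~H. Dooley and N.~J. Wildberger.
Harmonic analysis and the global exponential map for compact Lie
groups.  {\em Funct. Anal. Appl.}, 27:21--27, 1993.

\bibitem{ev} P.~Etingof and A.~Varchenko.
Exchange dynamical quantum groups.
{\em Comm. Math. Phys.}, 205:19--52, 1999.

\bibitem{fo} R.~Forman.
Small volume limits of 2-d Yang-Mills.
{\em Comm. Math. Phys.}, 151:39--52, 1993.

\bibitem{fk} C.~Frohman and J.~Kania-Bartoszynska.
Shadow world evaluation of the Yang-Mills measure.  math/0205193.

\bibitem{fg} T.~Fujimori and P.~Glass.
Resurgence in 2-dimensional Yang-Mills and a genus altering
deformation.  arXiv:2212.11988.

\bibitem{gr} L.~Griguolo.
The instanton contributions to Yang-Mills theory on the torus:
localization, Wilson loops and the perturbative expansion.
hep-th/9811050.

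\bibitem{gp} L.~Griguolo, R.~Panerai, J.~Papalini, D.~Seminara, and
I.~Yaakov.  Localization and resummation of unstable instantons in 2d
Yang-Mills.  arXiv:2403.00053.

\bibitem{gm} D.~J. Gross and A.~Matytsin.
Some properties of large $N$ two dimensional Yang-Mills theory.
hep-th/9410054.

\bibitem{hu} J.~E. Humphreys.
{\em Representations of semisimple Lie algebras in the BGG category
$\mathcal{O}$}.  Amer. Math. Soc., 2008.

\bibitem{le:ym} T.~L\'evy.
Yang-Mills measure on compact surfaces.
{\em Mem. Amer. Math. Soc.}, 166(790), 2003.

\bibitem{le:co} T.~L\'evy.
A combinatorial formula for Wilson loop expectations on compact
surfaces.  arXiv:2603.08509.

\bibitem{ng} T.~Nguyen.
Quantum Yang-Mills theory in two dimensions: exact versus perturbative.
arXiv:1508.06305.

\bibitem{pa} P.-E. Paradan.
The moment map and equivariant cohomology with generalized
coefficients.  {\em Topology}, 39:401--444, 2000.

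\bibitem{se} A.~N. Sengupta.
The volume measure for flat connections as limit of the Yang-Mills
measure.  {\em J. Geom. Phys.}, 47:398--426, 2003.

\bibitem{sz} A.~Szenes.
Iterated residues and multiple Bernoulli polynomials.
{\em Internat. Math. Res. Notices}, (18):937--956, 1998.

\bibitem{wi:qg} E.~Witten.
On quantum gauge theories in two dimensions.
{\em Comm. Math. Phys.}, 141:153--209, 1991.

\bibitem{wi:tw} E.~Witten.
Two-dimensional gauge theories revisited.
{\em J. Geom. Phys.}, 9:303--368, 1992.

\bibitem{wo} C.~T. Woodward.
Localization for the norm-square of the moment map and the
two-dimensional Yang-Mills integral.
{\em J. Symplectic Geom.}, 3:17--54, 2005.

\bibitem{za} D.~Zagier.
Values of zeta functions and their applications.  In {\em First
European Congress of Mathematics, Vol. II}, pages 497--512.
Birkh\"auser, 1994.

\bibitem{zw} M.~Zworski.
{\em Semiclassical analysis}.  Amer. Math. Soc., 2012.

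\end{thebibliography}

\end{document}
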